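\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{thmA}{\bf Theorem A}
\newtheorem*{corB}{\bf Corollary B}
\newtheorem*{thmC}{\bf Theorem C}
\newtheorem*{thmD}{\bf Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Cx}{\mathbb C}
\newcommand{\sph}{\mathbb S}
\newcommand{\gG}{\mathsf G}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\gO}{\mathsf O}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\lieL}{\mathfrak L}
\newcommand{\VF}{\mathfrak X}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tri}{\mathrm{Tri}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dv}{\operatorname{div}}
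\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Polynomial automorphisms of products of spheres]{Products of spheres with a dense group of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the products of two or more round spheres on which every volume preserving diffeomorphism isotopic to the identity is a smooth limit of polynomial automorphisms. This happens exactly when the dimensions of all factors lie in one interval $[2^k,2^{k+1})$ with $k\geq 1$. On $\sph^3\times\sph^3$ the polynomial automorphisms are dense in the whole group of volume preserving diffeomorphisms, exotic components included.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The approximation of smooth maps by algebraic ones is one of the oldest themes of real algebraic geometry. It is especially delicate for diffeomorphisms, where one wants the inverse to be algebraic as well. Most positive results concern \emph{birational diffeomorphisms}, i.e., bijections given in both directions by rational functions whose denominators have no real zeros. By work of A. Lukacki\u{\i} \cite{Lu}, they approximate every diffeomorphism of $\sph^n$, $n\geq2$, that is isotopic to the identity. J. Huisman and F. Mangolte \cite{HM} showed that they act $m$-transitively, for every $m$, on compact real rational surfaces. J. Koll\'ar and F. Mangolte \cite{KM} proved that they are dense in the full diffeomorphism group of such a surface, and asked what happens for other rational varieties.

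Much less is known if denominators are not allowed. A \emph{polynomial automorphism} of a real algebraic set is a bijection which, together with its inverse, is the restriction of a polynomial map. The usual source of large groups of such maps is algebraic actions of the additive group, see \cite{AFKKZ} and, over the reals, \cite{KuM}. On a compact set these actions are trivial, since a bounded polynomial curve is constant. The theory of E. Anders\'en and L. Lempert \cite{AL} has recently been adapted to real forms by F. Deng, G. Huang, F. Kutzschebauch and E. Wold \cite{DHKW}, but there the approximating automorphisms are holomorphic and need not be polynomial.

The basic compact examples suggest rigidity. The polynomial automorphisms of a torus are affine. B. Totaro \cite{To} proved that those of $\sph^n$ are orthogonal if $n$ is a power of two. So one is led to the polynomial version of the approximation problem: is there a compact algebraic manifold of dimension at least two on which polynomial automorphisms approximate the volume preserving diffeomorphisms? We know of no earlier example.

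Here we answer this question affirmatively, and decide it for all products of at least two spheres. Let $\sph^n\subset\R^{n+1}$ be the unit sphere, $n\geq1$, and let
\[
M=\sph^{n_1}\times\cdots\times\sph^{n_r}
\]
with its Riemannian measure $\mu$. Write $\Aut(M)$ for the group of polynomial automorphisms, $\Diff(M,\mu)$ for the group of diffeomorphisms preserving $\mu$, and $\Diff_0(M,\mu)$ for the subgroup of those isotopic to the identity. Closures are taken in the $C^\infty$ topology. The restriction to volume preserving maps is forced, as $\Aut(M)\subset\Diff(M,\mu)$, see Lemma \ref{lemvolume}. We call $\ell(n)=\lfloor\log_2n\rfloor$ the \emph{level} of $\sph^n$.

\begin{thmA}
Suppose $r\geq2$. The closure of $\Aut(M)$ contains $\Diff_0(M,\mu)$ if and only if $\ell(n_1)=\cdots=\ell(n_r)\geq1$.
\end{thmA}

Thus approximation holds on $\sph^2\times\sph^2$ and $\sph^4\times\sph^7$, and fails on $\sph^3\times\sph^4$ and $\sph^7\times\sph^8$. Although $\Aut(\sph^2)=\gO(3)$, the map $f\times\mathrm{id}$ is a limit of polynomial automorphisms of $\sph^2\times\sph^2$ for every $f\in\Diff_0(\sph^2,\mu)$. The proof also gives interpolation.

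\begin{corB}
Suppose $r\geq2$ and $\ell(n_1)=\cdots=\ell(n_r)\geq1$. Then $\Aut(M)$ acts $m$-transitively on $M$ for every $m$. Every $f\in\overline{\Aut(M)}$ is a limit of polynomial automorphisms which agree with $f$ on a prescribed finite set.
\end{corB}

When the levels differ, we can say what takes the place of $\Diff(M,\mu)$. Collect the factors of equal level into \emph{blocks} and write $M=N_1\times\cdots\times N_s$, with increasing levels. We call a diffeomorphism \emph{triangular} if it and its inverse have the form
\begin{equation}\label{eqtriangular}
\Phi(y_1,\dots,y_s)=\big(\Phi_1(y_1),\,\Phi_2(y_1,y_2),\,\dots,\,\Phi_s(y_1,\dots,y_s)\big).
\end{equation}
Let $\Tri(M,\mu)$ be the group of triangular $\Phi\in\Diff(M,\mu)$ such that $\Phi_a$ is an isometry in the variable $y_a$ whenever $N_a$ is a single sphere. Let $\Tri_0(M,\mu)$ consist of the elements joined to the identity by a smooth path in this group.

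\begin{thmC}
Suppose all $n_i\geq2$.
\begin{enumerate}
\item Every polynomial automorphism of $M$ is triangular.
\item The closure of $\Aut(M)$ contains $\Tri_0(M,\mu)$.
\item If $\Aut(\sph^n)=\gO(n+1)$ for each block that is a single sphere $\sph^n$, then $\Aut(M)\subset\Tri(M,\mu)$.
\end{enumerate}
\end{thmC}

The hypothesis in (3) is empty if no level occurs exactly once, and by Totaro's theorem it holds when these $n$ are powers of two. We prove nothing new about the automorphisms of a single sphere.

Theorem A does not say which other components of $\Diff(M,\mu)$ contain polynomial automorphisms, and we do not determine them in general. In one case all of them do. This gives a polynomial counterpart of the theorem of Koll\'ar and Mangolte.

\begin{thmD}
A diffeomorphism of $\sph^3\times\sph^3$ is a limit of polynomial automorphisms if and only if it preserves $\mu$. For $M=\sph^7\times\sph^7$, the closure of $\Aut(M)$ has index at most two in $\Diff(M,\mu)$.
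\end{thmD}

In particular, birational diffeomorphisms are dense in $\Diff(\sph^3\times\sph^3)$, see Corollary \ref{corbirational}.

The passage from vector fields to diffeomorphisms follows \cite{Lu} and \cite{AL}. The obstacle is that the flow of a shear on $M$, which rotates one factor with a speed depending on another, is not polynomial. We replace shears by conjugates of rotations, a device used by A. Pressley and G. Segal for polynomial loops \cite[\S3.5]{PS}. This requires polynomial maps between the factors that separate points. The classical maps between spheres are even or odd, and are not sufficient. The main construction is therefore a polynomial self-map of an odd dimensional sphere which is neither.

Section 2 fixes notation and contains the general lemmas on groups of diffeomorphisms. The separating maps are constructed in Section 3. Section 4 treats factors of the same level and proves the sufficiency in Theorem A, as well as Corollary B. Section 5 proves the necessity and Theorem C, and Section 6 proves Theorem D. Appendix A supplies an auxiliary polynomial map needed in Section 3. Appendix B lists the results in low dimensions.

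\section{Preliminaries}

We gather here the facts on polynomial maps and vector fields that are needed later. A general reference for polynomial maps between spheres is \cite[Chapter 13]{BCR}.

Points of $M$ are written as $(x_1,\dots,x_r)$. Let $\gG=\prod_i\SO(n_i+1)$. We regard $\lieg_i=\mathfrak{so}(n_i+1)$ as a space of Killing fields tangent to the $i$-th factor. The space of smooth vector fields is $\VF(M)$, and $\VF_\mu(M)$ is the subspace of divergence free ones.

\begin{lem}\label{lemvolume}
Every polynomial automorphism of $M$ preserves $\mu$.
\end{lem}

\begin{proof}
The Jacobian $J$ of $\Phi\in\Aut(M)$ with respect to the Riemannian volume form is a polynomial function. By the chain rule for $\Phi^{-1}\circ\Phi$, so is $1/J$. On a great circle of a factor both are real trigonometric polynomials, and the degrees of these add under multiplication. So $J$ is constant on all such circles, hence on $M$. Integration gives $J=\pm1$.
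\end{proof}

The levels enter through a theorem of R. Wood \cite{Wo}.

\begin{thm}[Wood]\label{thmWood}
If $\ell(m)<\ell(n)$, then every polynomial map $\sph^n\to\sph^m$ is constant.
\end{thm}

Wood states this for $n=2^k$ and $m=n-1$. The general case follows by restriction to great subspheres of dimension $2^{\ell(n)}$.

We also use two consequences of J. Moser's theorem \cite{Mo}. Every diffeomorphism of $M$ is isotopic to one preserving $\mu$, and every element of $\Diff_0(M,\mu)$ is the time one map of a smooth time dependent divergence free vector field.

\begin{defn}
Let $i\neq j$ and let $\gamma:\sph^{n_j}\to\gO(n_i+1)$ be a polynomial map. The \emph{twist} by $\gamma$ replaces $x_i$ by $\gamma(x_j)x_i$ and fixes the other coordinates.
\end{defn}

A twist is a polynomial automorphism, its inverse being the twist by the transpose $\gamma^t$.

\begin{defn}
For a group $\gG\subset\Gamma\subset\Diff(M)$, let $\mathcal E(\Gamma)$ be the set of smooth vector fields whose flows lie in $\Gamma$. Let $\lieL(\Gamma)$ be the closure of its linear span.
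\end{defn}

\begin{lem}\label{lemflows}
\begin{enumerate}
\item $\lieL(\Gamma)$ is a $\Gamma$-invariant Lie subalgebra of $\VF(M)$.
\item If $\xi_t$ is a smooth time dependent vector field with $\xi_t\in\lieL(\Gamma)$ for all $t\in[0,1]$, then its time one map lies in $\overline\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\mathcal E(\Gamma)$ is $\Gamma$-invariant, and hence so is $\lieL(\Gamma)$. If $\xi\in\mathcal E(\Gamma)$ has flow $\phi^\xi_t$ and $\eta\in\lieL(\Gamma)$, then
\[
[\xi,\eta]=\lim_{t\to0}t^{-1}\big(\eta-(\phi^\xi_t)_*\eta\big)\in\lieL(\Gamma).
\]
Linearity and continuity of the bracket give (1).

The set of vector fields whose flows lie in the group $\overline\Gamma$ is closed, and is stable under scalar multiplication. It is stable under addition by the product formula $\phi_t^{\xi+\eta}=\lim_\nu(\phi^\xi_{t/\nu}\circ\phi^\eta_{t/\nu})^\nu$. So it contains $\lieL(\Gamma)$. The time one map of $\xi_t$ is the limit of the compositions of the time $1/\nu$ maps of the fields $\xi_{j/\nu}$, $0\leq j<\nu$. Both limits hold in $C^\infty$, as one sees by applying the usual $C^0$ statements to the prolonged flows on jet bundles. This proves (2).
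\end{proof}

\begin{lem}\label{lemorthogonal}
If $\mathfrak V\subsetneq\mathfrak W$ are closed $\gG$-invariant subspaces of $\VF(M)$, then some nonzero element of $\mathfrak W$ is $L^2$-orthogonal to $\mathfrak V$.
\end{lem}

\begin{proof}
The isotypic projections $P_\lambda$ are given by integration over $\gG$. They preserve both subspaces and are $L^2$-orthogonal projections. They have finite rank by Frobenius reciprocity, since $\gG$ is transitive on $M$. The sum of the $P_\lambda\mathfrak W$ is dense in $\mathfrak W$, so $P_\lambda\mathfrak V\neq P_\lambda\mathfrak W$ for some $\lambda$. Take a nonzero element of $P_\lambda\mathfrak W$ orthogonal to $P_\lambda\mathfrak V$.
\end{proof}

We say that a smooth $1$-form $\theta$ \emph{annihilates} $\mathfrak V$ if $\int_M\theta(\xi)\,d\mu=0$ for all $\xi\in\mathfrak V$.

\section{Polynomial maps between spheres which separate points}

This section shows that whenever Wood's theorem allows a nonconstant map to a sphere of dimension at least two, there are enough maps to separate points, even up to sign.

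\begin{prop}\label{propseparate}
Suppose $m\geq2$ and $\ell(n)\leq\ell(m)$. For any two distinct points $p,q\in\sph^n$ there is a polynomial map $F:\sph^n\to\sph^m$ with $F(p)\neq\pm F(q)$.
\end{prop}

The difficult pair is $q=-p$. To handle it, we construct an even map in which all coordinates but one have a common positive factor. We then apply a rational reflection whose denominator is this factor.

\begin{lem}\label{lemparity}
For odd $N\geq3$ there are a polynomial map $H:\sph^N\to\sph^N$ and a point $p$ with $H(-p)\neq\pm H(p)$.
\end{lem}

\begin{proof}
The polynomial
\[
P(t)=1-t(1-t)(1+t)^2
\]
is nonnegative on $\R$. Indeed, $t(1-t)\leq0$ outside $[0,1]$, while $t(1-t)\leq1/4$ and $(1+t)^2\leq4$ on $[0,1]$. Hence $P(t)=|\varphi(t)|^2$ on $\R$ for some $\varphi\in\Cx[t]$. Since $P(-1)=1$, we may multiply $\varphi$ by a complex number of modulus one so that $\varphi(-1)=1$. Then $\varphi=a+i(1+t)b$ with $a,b\in\R[t]$, and
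\begin{equation}\label{eqab}
a^2+(1+t)^2\big(b^2+t(1-t)\big)=1,\qquad a(-1)=1.
\end{equation}

Let $N=2h+1$. Write the points of $\sph^N$ as $(z,w)\in\Cx\times\Cx^h$ and put $t=|z|^2$. In the Euclidean space $\R\times\Cx^h=\R^N$ consider
\[
V=(b(t),\,zw),\qquad u=(1,\,z,0,\dots,0).
\]
We have $|V|^2=b^2+t(1-t)$ and $|u|^2=1+t$. Define
\[
H=\big(a(t),\ (1+t)V-2\ip{V,u}u\big)\in\R\times\R^N.
\]
The second entry is the reflection of $(1+t)V$ in $u^\perp$. So $|H|=1$ by \eqref{eqab}.

Since $\ip{V,u}=b(t)+t\operatorname{Re}w_1$, the first two real coordinates of $H$ are
\[
a(t)\qquad\text{and}\qquad(t-1)b(t)-2t\operatorname{Re}w_1.
\]
As $a$ is not the zero polynomial, there is a point $p=(z,w)$ with $a(t)\neq0$ and $t\operatorname{Re}w_1\neq0$. The first coordinate shows that $H(-p)\neq-H(p)$, and the second that $H(-p)\neq H(p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propseparate}]
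Let $k=\ell(m)\geq1$ and $N=2^{k+1}-1$. Since $\sph^n\subset\sph^N$ and $\sph^{2^k}\subset\sph^m$, we may assume $n=N$ and $m=2^k$. Proposition \ref{propconverse} provides a nonconstant polynomial map $F_0:\sph^N\to\sph^{2^k}$.

\textsc{Case A.} Suppose the distance $d$ between $p$ and $q$ is less than $\pi$. If no map $F_0\circ g$ with $g\in\gO(N+1)$ has the required property, then $F_0(x)=\pm F_0(y)$ for all $x,y$ at distance $d$. Two steps of length $d$ lead from $x$ to any point in a neighborhood of $x$. So $F_0$ is locally constant up to sign, hence constant, a contradiction.

\textsc{Case B.} Suppose $q=-p$. After a rotation, $p$ is the point of Lemma \ref{lemparity}. Apply Case A to $H(p)$ and $H(q)$, and compose the resulting map with $H$.
\end{proof}

\section{Products whose factors have the same level}

From now on $\lieL=\lieL(\Aut(M))$. By Lemma \ref{lemvolume} it is contained in $\VF_\mu(M)$. The goal of this section is

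\begin{thm}\label{thmsamelevel}
If $r\geq2$ and $\ell(n_1)=\cdots=\ell(n_r)\geq1$, then $\lieL=\VF_\mu(M)$.
\end{thm}

Together with Lemma \ref{lemflows} and Moser's theorem, this proves the sufficiency in Theorem A. We first obtain the shears as limits, and then show that they generate.

\subsection{Shears}
The next statement does not assume that the levels are equal.

\begin{prop}\label{propshears}
Suppose all $n_j\geq2$, and fix $i$. Let $f\in C^\infty(M)$ depend only on the variables $x_j$ with $j\neq i$ and $\ell(n_j)\leq\ell(n_i)$. Then $fX\in\lieL$ for all $X\in\lieg_i$.
\end{prop}

\begin{proof}
Let $A$ be the closed space of smooth functions $f$, independent of $x_i$, with $f\lieg_i\subset\lieL$. It contains the constants. It is an algebra, because $[fX,f'Y]=ff'[X,Y]$ for $X,Y\in\lieg_i$, and $[\lieg_i,\lieg_i]=\lieg_i$. Sums of products of functions of the individual variables are dense. So it suffices to show that $A_j=A\cap C^\infty(\sph^{n_j})$ equals $C^\infty(\sph^{n_j})$ for each $j$ as in the statement.

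\textsc{Step I.} We show that $A_j$ separates points. A smooth map $\zeta:\sph^{n_j}\to\lieg_i$ defines the vector field $\zeta(x_j)x_i$ on $M$. Suppose this field lies in $\lieL$. Then so does the field of $\Ad(g)\circ\zeta$, for every $g\in\gO(n_i+1)$. The representation of $\gO(n_i+1)$ on $\lieg_i=\Lambda^2\R^{n_i+1}$ is absolutely irreducible. This includes $n_i=3$, where a reflection exchanges the two simple ideals. By Burnside's theorem the maps $\Ad(g)$ span $\mathrm{End}(\lieg_i)$. Using endomorphisms of rank one, we see that all coordinate functions of $\zeta$ belong to $A_j$.

The twist by $\gamma$ carries $X\in\lieg_i$ to the field of $\zeta=\Ad(\gamma)X$. Hence the matrix coefficients of $\Ad(\gamma)$ belong to $A_j$ for every polynomial $\gamma:\sph^{n_j}\to\gO(n_i+1)$.

Given $p\neq q$, take $F:\sph^{n_j}\to\sph^{n_i}$ from Proposition \ref{propseparate} and let $\gamma=I-2FF^t$. The reflections $\gamma(p)$ and $\gamma(q)$ are distinct. They are not negatives of each other, since $n_i\geq2$. The kernel of $\Ad$ is $\{\pm I\}$, so $\Ad(\gamma(p))\neq\Ad(\gamma(q))$.

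\textsc{Step II.} The algebra $A_j$ is invariant under $\gO(n_j+1)$ and contains a nonconstant function. So at each point the differentials of its elements span a nonzero subspace invariant under the isotropy group. The isotropy representation is irreducible, so they span the cotangent space. By Step I and compactness, finitely many elements of $A_j$ define an embedding of $\sph^{n_j}$ in a Euclidean space. Polynomials in these are dense in $C^\infty(\sph^{n_j})$ by the Weierstrass theorem.
\end{proof}

\subsection{Divergence free vector fields}
The use of the bracket \eqref{eqbracket} below is familiar from the volume density property, see S. Kaliman and F. Kutzschebauch \cite{KK}.

\begin{proof}[Proof of Theorem \ref{thmsamelevel}]
We show that every $1$-form $\theta$ annihilating $\lieL$ is closed. This is enough. Indeed, if $\lieL\neq\VF_\mu(M)$, then Lemma \ref{lemorthogonal} gives a nonzero coclosed $\theta$ annihilating $\lieL$. It would be harmonic, whereas $H^1(M;\R)=0$.

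\textsc{Step I.} We claim that $d\theta$ has no mixed components, i.e., $d\theta(X,Y)=0$ for $X\in\lieg_i$ and $Y\in\lieg_j$ with $i\neq j$. Let $f$ be independent of $x_i$ and $g$ independent of $x_j$. Since $[X,Y]=0$, the function $h=fg$ satisfies
\begin{equation}\label{eqbracket}
[fX,gY]=(Xh)Y-(Yh)X.
\end{equation}
This field lies in $\lieL$ by Proposition \ref{propshears}. Integration by parts gives
\[
0=\int_M\big((Xh)\theta(Y)-(Yh)\theta(X)\big)\,d\mu=-\int_Mh\,d\theta(X,Y)\,d\mu.
\]
The products $h$ span a dense subspace of $C^\infty(M)$, and the claim follows.

\textsc{Step II.} By Step I, $d\theta=\sum_i\beta_i$, where $\beta_i$ involves only differentials in the $i$-th factor. For $j\neq i$, consider the part of $d(d\theta)=0$ of degree two in the $i$-th factor and degree one in the $j$-th. It says that $\beta_i$ does not depend on $x_j$. So $\beta_i$ is pulled back from $\sph^{n_i}$.

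For $\xi\in\lieL$, the Lie derivative $L_\xi\theta$ also annihilates $\lieL$. In fact, as $\xi$ is divergence free,
\[
\int_M(L_\xi\theta)(\eta)\,d\mu=-\int_M\theta([\xi,\eta])\,d\mu=0\qquad\text{for }\eta\in\lieL.
\]
Take $\xi=f(x_j)X$ with $X\in\lieg_i$ and $j\neq i$. Then
\[
d(L_\xi\theta)=d(f\,\iota_X\beta_i)=df\wedge\iota_X\beta_i+f\,d(\iota_X\beta_i).
\]
By Step I the mixed part $df\wedge\iota_X\beta_i$ vanishes. Choosing $f$ nonconstant gives $\iota_X\beta_i=0$. The fields $X$ span the tangent spaces of $\sph^{n_i}$, so $\beta_i=0$.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Corollary B]
Let $C_m$ be the connected manifold of ordered $m$-tuples of distinct points of $M$, and let $q\in C_m$. Since $\dim M\geq2$, the evaluation map $\VF_\mu(M)\to T_qC_m$ is onto. By Theorem \ref{thmsamelevel} there are $\xi_1,\dots,\xi_d\in\mathcal E(\Aut(M))$ whose values form a basis of $T_qC_m$. For $t\in\R^d$ put
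\[
\Psi_t=\phi^{\xi_1}_{t_1}\circ\cdots\circ\phi^{\xi_d}_{t_d}\in\Aut(M).
\]
The map $t\mapsto\Psi_t(q)$ is a local diffeomorphism at $0$. So all orbits of $\Aut(M)$ in $C_m$ are open, and there is only one.

Now let $\Phi_\nu\in\Aut(M)$ converge to $f$, let $p\in C_m$, and take $q=f(p)$. For large $\nu$ we have $\Phi_\nu(p)=\Psi_{t_\nu}(q)$ with $t_\nu\to0$. The automorphisms $\Psi_{t_\nu}^{-1}\circ\Phi_\nu$ send $p$ to $q$ and converge to $f$.
\end{proof}

\section{Products with factors of different levels}

Here Wood's theorem produces invariant fibrations. We first deduce that approximation fails, and then determine what can still be approximated.

\begin{proof}[Proof of the necessity in Theorem A]
There are two cases.

\textsc{Case A.} Suppose $\ell(n_i)<\ell(n_j)$. By Theorem \ref{thmWood}, the $i$-th component of a polynomial map $M\to M$ is independent of $x_j$. This property passes to limits. Take $0\neq X\in\lieg_i$ and a nonconstant function $f(x_j)$. The flow of $f(x_j)X$ lies in $\Diff_0(M,\mu)$, but does not have this property for small positive times.

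\textsc{Case B.} Suppose all $n_i=1$. A polynomial map $u:M\to\sph^1\subset\Cx$ is a Laurent polynomial in the complex coordinates of the circles. It is invertible as such, since $u\bar u=1$, and so it is a monomial. Thus $\Aut(M)$ lies in the closed group of affine maps of the torus. This group does not contain the flow of $f(x_2)X$ for $0\neq X\in\lieg_1$ and $f$ nonconstant.
\end{proof}

\begin{proof}[Proof of Theorem C]
Part (1) follows from Theorem \ref{thmWood}, applied as in Case A to $\Phi$ and $\Phi^{-1}$. For fixed $y_1,\dots,y_{a-1}$, the map $\Phi_a$ in \eqref{eqtriangular} is then a polynomial automorphism of $N_a$. This gives (3). For (2), by Lemma \ref{lemflows} it suffices to show that $\xi=\dot\Phi_t\circ\Phi_t^{-1}$ lies in $\lieL$ for every smooth path $\Phi_t$ in $\Tri(M,\mu)$.

\textsc{Step I.} We have $\xi=\xi_1+\cdots+\xi_s$, where $\xi_a$ is tangent to $N_a$ and depends only on $y_1,\dots,y_a$. Integrating $\sum_a\dv\xi_a=0$ over $N_s$ gives $\sum_{a<s}\dv\xi_a=0$, and hence $\dv\xi_s=0$. By induction every $\xi_a$ is divergence free. So $\xi_a$ is a smooth map from $B=N_1\times\cdots\times N_{a-1}$ to $\VF_\mu(N_a)$.

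\textsc{Step II.} Let $\mathfrak k$ be the sum of the $\lieg_i$ belonging to the block $N_a$. By Proposition \ref{propshears}, $fX\in\lieL$ for $f\in C^\infty(B)$ and $X\in\mathfrak k$. If $N_a$ is a single sphere, then $\xi_a$ takes its values in $\mathfrak k$, and so $\xi_a\in\lieL$.

Otherwise $\VF_\mu(N_a)\subset\lieL$ by Theorem \ref{thmsamelevel}, since $\Aut(N_a)\subset\Aut(M)$. The field $\xi_a$ is a limit of finite sums of fields $f\eta$, where $f\in C^\infty(B)$ and $\eta$ lies in a finite dimensional irreducible $\mathfrak k$-submodule of $\VF_\mu(N_a)$. This module is nontrivial, because the isotropy representation of $N_a$ has no nonzero fixed vector. So $\eta=\sum_\nu[X_\nu,\eta_\nu]$ with $X_\nu\in\mathfrak k$ and $\eta_\nu\in\VF_\mu(N_a)$. As $\eta_\nu f=0$, we get $f\eta=\sum_\nu[fX_\nu,\eta_\nu]\in\lieL$.
\end{proof}

\section{The isotopy classes on $\sph^3\times\sph^3$ and $\sph^7\times\sph^7$}

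Let $M=\sph^n\times\sph^n$ with $n=3$ or $7$, and view $\sph^n$ as the unit quaternions or octonions. We recall the structure of the group $\mathcal M$ of isotopy classes of orientation preserving diffeomorphisms of $M$. M. Kreck \cite{Kre} established exact sequences
\begin{gather*}
1\to\mathcal T\to\mathcal M\to\SL_2(\Z)\to1,\\
1\to\Theta_{2n+1}\to\mathcal T\xrightarrow{\ \rho\ }\mathrm{Hom}\big(H_n(M),S\pi_n\SO(n)\big)\to1.
\end{gather*}
The first comes from the action on $H_n(M)$. In the second, $\Theta_{2n+1}$ is the group of homotopy spheres and is central. The group $S\pi_n\SO(n)\cong\Z$ is the image of $\pi_n\SO(n)$ in $\pi_n\SO(n+1)$. If a diffeomorphism representing a class in $\mathcal T$ fixes an embedded $n$-sphere pointwise, then the value of $\rho$ on that sphere is given by the induced automorphism of its trivial normal bundle.

The commutator subgroup $[\mathcal T,\mathcal T]$ equals $\Theta_7$ for $n=3$, and has index two in $\Theta_{15}$ for $n=7$. See N. Krylov \cite{Kry} for $n=3$, and for both cases the computation of $H_1(\mathcal T)$ stated in the introduction of M. Krannich's paper \cite{Kra}.

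\begin{proof}[Proof of Theorem D]
By Lemma \ref{lemvolume}, Theorem A and Moser's theorem, the index of $\overline{\Aut(M)}$ in $\Diff(M,\mu)$ equals the index of the image $Q$ of $\Aut(M)$ in $\pi_0\Diff(M)$.

A reflection of one factor reverses the orientation. The twists $(x,y)\mapsto(xy,y)$ and $(x,y)\mapsto(x,xy)$ act on $H_n(M)$ by the two elementary matrices, which generate $\SL_2(\Z)$. So the index is $[\mathcal T:Q\cap\mathcal T]$.

Next consider the twist $\tau(x,y)=(x,xy\bar x)$. It fixes $\sph^n\times\{1\}$ and $\{1\}\times\sph^n$ pointwise, so its class lies in $\mathcal T$. On the normal bundle of the second sphere it induces the identity, since it preserves the coordinate $x$. On the normal bundle of the first it induces the map $\sph^n\to\SO(n)$ given by conjugation on the imaginary elements. This map generates $\pi_n\SO(n)$: for $n=3$ it is the universal covering, and for $n=7$ see \cite{TSY}. So the classes of $\tau$ and of its counterpart $(x,y)\mapsto(yx\bar y,y)$ generate $\mathcal T/\Theta_{2n+1}$.

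Since $\Theta_{2n+1}$ is central, it follows that $Q$ contains $[\mathcal T,\mathcal T]$. The index is therefore at most that of $[\mathcal T,\mathcal T]$ in $\Theta_{2n+1}$, which is one for $n=3$ and two for $n=7$.
\end{proof}

M\"obius transformations of a sphere are birational diffeomorphisms. Adding those of a single factor removes the volume constraint.

\begin{cor}\label{corbirational}
Let $M$ be a product of at least two spheres of the same positive level. Let $\Gamma$ be generated by $\Aut(M)$ and the M\"obius group of the first factor. Then $\overline\Gamma$ contains every diffeomorphism isotopic to the identity. For $M=\sph^3\times\sph^3$ we have $\overline\Gamma=\Diff(M)$.
\end{cor}

\begin{proof}
Let $\theta$ annihilate $\lieL(\Gamma)$. It annihilates $\VF_\mu(M)$ by Theorem \ref{thmsamelevel}, so $\theta=d\psi$. For a linear function $h$ on the first factor, $\nabla h$ generates M\"obius transformations and has divergence $-n_1h$. Hence for all $\xi\in\VF_\mu(M)$,
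\[
0=\int_Md\psi([\xi,\nabla h])\,d\mu=-\int_M\psi\,\xi(\dv\nabla h)\,d\mu=n_1\int_M\psi\,dh(\xi)\,d\mu.
\]
So $\psi\,dh$ is exact and $d\psi\wedge dh=0$. The forms $dh$ span a space of dimension $n_1\geq2$ at each point, and therefore $\theta=0$. Lemma \ref{lemorthogonal} gives $\lieL(\Gamma)=\VF(M)$, and Lemma \ref{lemflows} gives the first assertion. The second follows from Theorem D and Moser's theorem.
\end{proof}

\appendix

\section{A converse to Wood's theorem}

In Section 3 we used the following map. For $k\leq4$ it can be obtained by composing classical quadratic Hopf maps. We have no reference for larger $k$, so we give a proof. It combines the Hopf construction with a doubling of matrices of the kind used by A. Pfister \cite{Pf}.

\begin{prop}\label{propconverse}
For every $k\geq1$ there is a nonconstant polynomial map $\sph^{2^{k+1}-1}\to\sph^{2^k}$.
\end{prop}

\begin{proof}
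Let $R$ be the ring of polynomial functions on $\sph^{2^{k+1}-1}$. Let $D_j$ be the set of $f\in R$ such that $T^tT=TT^t=fI$ for some $2^j\times2^j$ matrix $T$ over $R$. Then $D_0$ is the set of squares, $D_j\subset D_{j+1}$, and $D_j$ is closed under products. Moreover, the matrix
\[
\begin{pmatrix}gI&T\\-T^t&gI\end{pmatrix}
\]
shows that $g^2+f\in D_{j+1}$ for $g\in R$ and $f\in D_j$.

Call $(f_1,\dots,f_p)\in R^p$ a \emph{partition} if it maps the sphere onto the simplex $\{t_i\geq0,\ \sum t_i=1\}$. If $p\geq3$, then
\begin{equation}\label{eqmove}
\big((1-2f_1)^2+4f_1f_2,\ 4f_1f_3,\ \dots,\ 4f_1f_p\big)
\end{equation}
is a partition with $p-1$ entries. Indeed, its entries are nonnegative with sum $(1-2f_1)^2+4f_1(1-f_1)=1$. On the set $f_1=1/2$ it equals $(2f_2,\dots,2f_p)$, and so it takes every value in the smaller simplex.

Suppose that $f_1,f_2\in D_j$. Then the first entry of \eqref{eqmove} lies in $D_{j+1}$. For $i\geq3$, the entry $4f_1f_i$ lies in $D_j$ or $D_{j+1}$ whenever $f_i$ does. Thus a partition with $2q\geq4$ entries in $D_j$ can be changed into one with $q$ entries in $D_{j+1}$, by dividing the entries into $q$ pairs and applying \eqref{eqmove} to one pair after another.

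Start with the squares of the $2^{k+1}$ coordinates, which lie in $D_0$. After $k$ rounds we have a partition $(f_1,f_2)$ with entries in $D_k$. Then $4f_1f_2\in D_k$, so it is the squared length of a column $v\in R^{2^k}$. The map $(1-2f_1,v)$ takes values in $\sph^{2^k}$, and it is nonconstant because $f_1$ is.
\end{proof}

\section{Results in low dimensions}

Table \ref{tablelow} lists the simply connected products of at least two spheres up to dimension seven. For $\sph^2\times\sph^4$ we use Totaro's theorem in Theorem C(3).

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|l|l|}
\hline
$\dim$ & $M$ & Closure of $\Aut(M)$\\
\hline\hline
$4$ & $\sph^2\times\sph^2$ & contains $\Diff_0(M,\mu)$\\
\hline
$5$ & $\sph^2\times\sph^3$ & contains $\Diff_0(M,\mu)$\\
\hline
$6$ & $\sph^2\times\sph^2\times\sph^2$ & contains $\Diff_0(M,\mu)$\\
$6$ & $\sph^3\times\sph^3$ & equals $\Diff(M,\mu)$\\
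$6$ & $\sph^2\times\sph^4$ & lies between $\Tri_0(M,\mu)$ and $\Tri(M,\mu)$\\
\hline
$7$ & $\sph^2\times\sph^2\times\sph^3$ & contains $\Diff_0(M,\mu)$\\
$7$ & $\sph^2\times\sph^5$, $\sph^3\times\sph^4$ & is triangular and contains $\Tri_0(M,\mu)$\\
\hline
\end{tabular}
\end{center}
\smallskip
\caption{Polynomial automorphisms in dimension at most seven.}\label{tablelow}
\end{table}

\end{document}
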